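\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gr}{\operatorname{gr}}

\title{On fundamental groups of boundary complexes of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension at least three, we construct smooth affine varieties whose boundary complexes have infinite fundamental group.
The examples are finite \'etale covers of the moduli spaces $M_{0,n}$.
Their compactifications carry infinite towers of \'etale covers in which all components of an ample divisor split completely.
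\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a smooth connected affine variety over $\mathbb{C}$ of dimension $d\ge 2$.
Let $X$ be a smooth projective compactification of $U$ whose boundary $D=X\setminus U$ is a divisor with simple normal crossings, with components $D_i$.
The \textit{boundary complex} $\Delta(D)$ has one $k$-simplex for each connected component of an intersection of $k+1$ of the $D_i$, and the simplices are glued according to the inclusions among these components.

\begin{thm}[\cite{Dan}, \cite{Ste}, \cite{Thu}, \cite{Pay}]
Up to homotopy equivalence, $\Delta(D)$ depends only on $U$.
\end{thm}

We write $\Delta(U)$ for this homotopy type.
Its rational homology is the top weight cohomology of $U$:
\begin{equation*}
\widetilde{H}_{i-1}(\Delta(U),\mathbb{Q})\cong \mathrm{Gr}^W_{2d}H^{2d-i}(U,\mathbb{Q}).
\end{equation*}
As $U$ is affine, $\Delta(U)$ therefore has the rational homology of a wedge of spheres of dimension $d-1$ (see \cite{Hac}, \cite{Pay}).

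How far the homotopy type resembles such a wedge is studied in \cite{Dan}, \cite{Pay} and \cite[Section 4.2]{EM}.
For $d=2$ the complex is a graph, so the problem begins with $d=3$.
The complex is a wedge of spheres if one of the $D_i$ is ample (\cite{Dan}, \cite[Proposition 4.3]{EM}), and it is a sphere for the character varieties treated in \cite{Sim}.
Nontrivial finite fundamental groups arise from free quotients.
For Calabi--Yau pairs whose dual complex has dimension at least two, Koll\'ar and Xu \cite{KX} proved that the fundamental group of the complex has finite profinite completion.
These results leave open the following question.

\begin{ques}\label{question}
Let $d\ge 3$.
\begin{enumerate}
\item Is $\pi_1(\Delta(U))$ finite for every smooth affine variety $U$ of dimension $d$?
\item Let $D=\bigcup D_i$ be the support of an effective ample divisor on a smooth projective variety $X$ of dimension $d$, and suppose that $D$ has simple normal crossings.
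Does the normal subgroup of $\pi_1(X)$ generated by the images of the groups $\pi_1(D_i)$ have finite index?
\end{enumerate}
\end{ques}

\begin{rem}
The two parts are equivalent.
Indeed, $\pi_1(D)\cong\pi_1(X)$ by the Lefschetz theorem, and the coverings of $\Delta(D)$ correspond to the coverings of $D$ which are trivial over each $D_i$.
Part (2) is the higher-dimensional form of a question that Nori \cite{Nori} asked for surfaces.
For positive results on Nori's question in the setting of linear representations, see \cite{LR} and \cite{Zuo}.
\end{rem}

Our main result answers Question \ref{question} in the negative in every dimension, already at the level of profinite completions.
We call a group \textit{residually $p$} if its homomorphisms to finite $p$-groups separate its elements.

\begin{thm}[Theorem \ref{main}]\label{main intro}
Let $d\ge 3$ and let $p$ be a prime.
The moduli space $M_{0,d+3}$ has a connected finite \'etale Galois cover $U$ of $p$-power degree with the following properties.
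\begin{enumerate}
\item The group $\pi_1(\Delta(U))$ surjects onto a residually $p$ group of exponential growth.
In particular, it is infinite and has infinite pro-$p$ completion.
\item There is a smooth projective compactification $X$ of $U$, whose boundary has simple normal crossings and supports an ample divisor, with a tower $\cdots\to X_2\to X_1\to X$ of connected finite \'etale Galois covers of unbounded $p$-power degree in which every boundary component splits completely.
\end{enumerate}
\end{thm}

The variety $U$ is smooth and affine of dimension $d$.
Thus $\Delta(U)$ has the rational homology of a wedge of $(d-1)$-spheres, but none of its finite covers is simply connected.
The same conclusions hold for a suitable finite \'etale cover of a dense open subset of any smooth variety of dimension $d$ (Corollary \ref{every variety}).

The proof compares two rates of growth.
Forgetting a marked point writes $\pi_1(M_{0,d+3})$ as a semidirect product $F\rtimes B$ with $F$ free of rank $d+1$.
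The group $B$, and the fundamental groups of the punctured neighborhoods of the boundary divisors, are built from free groups of rank at most $d$.
We let $F\rtimes B$ act on the completed group ring of $F$, and we divide this ring by relations which force each boundary group to act through a finite quotient.
The number of relations of degree $k$ is at most $d^k$ times a polynomial in $k$, and the relations may start in an arbitrarily high degree.
The ring has dimension $(d+1)^k$ in degree $k$, so the Golod--Shafarevich inequality shows that the quotient is infinite.

Adding relations of high degree to make prescribed subgroups finite is an idea of Golod \cite{Gol}.
It was developed in group theory in \cite{EJ}, and it is used to produce split primes in class field towers in \cite{HMR}.
Here it is applied to the fiber group $F$, equivariantly with respect to $B$.
Chenal \cite{Che} recently obtained a proper arithmetic surface with infinite \'etale fundamental group from a pro-$2$ group with finite inertia groups.
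The passage to a finite cover in Section \ref{section compactification} is of the same kind.

\begin{rem}
Infinite coverings which are trivial over many curves of a surface have been studied in connection with the Shafarevich conjecture \cite{BK}, to which a counterexample in dimension two has been announced in \cite{OAI}.
Examples on a surface $S$ do not give Theorem \ref{main intro} by pulling back to a product $S\times T$, because an ample divisor on $S\times T$ has a component dominating $S$.
\end{rem}

The paper is arranged as follows.
Section 2 collects facts on compactifications and the Golod--Shafarevich inequality.
In Section 3, we bound the Hilbert series of the groups attached to $M_{0,n}$ and its boundary.
In Section 4, we construct the infinite quotient.
In Section 5, we extend the corresponding covering across the boundary, and in Section 6 we prove the main theorem.

\section{Preliminaries}

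All varieties are over $\mathbb{C}$ and carry the classical topology.
We fix a prime $p$.

\begin{dfn}
A \textit{good compactification} of a smooth connected affine variety $V$ is a smooth projective variety $X$, containing $V$ as a dense open subset, such that $X\setminus V$ has simple normal crossings and is the support of an effective ample divisor.
\end{dfn}

\begin{lem}\label{good}
Let $V$ be a smooth connected affine variety of positive dimension, and let $f\colon V\to Y$ be a morphism to a projective variety.
Then $f$ extends to some good compactification of $V$.
\end{lem}

\begin{proof}
Embed $V$ as a closed subvariety of an affine space and take its projective closure.
The hyperplane at infinity cuts out an effective ample Cartier divisor whose support is the boundary.
By \cite{Hir}, finitely many blow-ups with centers in the boundary make the compactification smooth, give the boundary simple normal crossings, and make $f$ extend.

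Let $\sigma$ be one of these blow-ups, with exceptional Cartier divisor $E$, and let $L$ be an effective ample Cartier divisor whose support is the boundary of its target.
For $k\gg0$ the divisor $k\sigma^*L-E$ is ample and effective, and its support is the new boundary.
The lemma follows by induction.
\end{proof}

\begin{lem}\label{covering}
Let $V$ be a smooth connected affine variety of dimension at least two, and let $X$ be a good compactification with boundary $E=\bigcup E_i$.
Let $\widetilde{X}\to X$ be a connected Galois covering with group $\Gamma$, possibly infinite, which is trivial over each $E_i$.
Then $\Delta(E)$ is connected and $\pi_1(\Delta(E))$ surjects onto $\Gamma$.
\end{lem}

\begin{proof}
The set $E$ is a hyperplane section for some projective embedding of $X$.
By the Lefschetz theorem \cite[Theorem 7.4]{Mil}, we have $\pi_k(X,E)=0$ for $k<\dim X$.
Thus $E$ is connected and $\pi_1(E)\to\pi_1(X)$ is surjective.
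Hence the preimage $\widetilde{E}\subset\widetilde{X}$ of $E$ is connected.

The divisor $\widetilde{E}$ has simple normal crossings, and its components map isomorphically onto the $E_i$.
Call a connected component of an intersection of components a stratum.
Every stratum of $E$ lies in some $E_i$, so its preimage is a disjoint union of copies of it, permuted simply transitively by $\Gamma$.
These copies are exactly the strata of $\widetilde{E}$.
Therefore $\Gamma$ acts freely on the set of cells of the connected complex $\Delta(\widetilde{E})$, with quotient $\Delta(E)$.
This is a connected Galois covering of $\Delta(E)$ with group $\Gamma$.
\end{proof}

Let $A=\Fp\langle\!\langle u_1,\ldots,u_r\rangle\!\rangle$ be the ring of power series in $r$ noncommuting variables.
We denote its maximal ideal by $\m$ and give $A$ the $\m$-adic topology.
The next lemma is due to Golod and Shafarevich \cite{GS}, and in this filtered form to Vinberg \cite{Vin}.
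We include the proof.

\begin{lem}\label{GS}
Let $(\rho_\alpha)$ be a countable family in $A$, and let $w_\alpha\ge1$ be integers with $\rho_\alpha\in\m^{w_\alpha}$.
Let $J$ be the closure of the two-sided ideal generated by the $\rho_\alpha$, and put
\begin{equation*}
A_k:=A/(J+\m^{k+1}),\qquad a_k:=\dim_{\Fp}A_k\qquad(k\ge0).
\end{equation*}
If $0<\tau<1$ and
\begin{equation}\label{GS inequality}
1-r\tau+\sum_\alpha\tau^{w_\alpha}\le0,
\end{equation}
then the series $\sum_k a_k\tau^k$ diverges.
\end{lem}

\begin{proof}
Put $A_k=0$ and $a_k=0$ for $k<0$.
We have $\m=\bigoplus_iAu_i$ and $J\m=\bigoplus_iJu_i$.
Hence, for $k\ge0$, the space $\m/(J\m+\m^{k+1})$ has dimension $ra_{k-1}$.
It surjects onto $\m/(J+\m^{k+1})$, which has dimension $a_k-1$.
The kernel is spanned by the classes of the elements $c\rho_\alpha$ with $c\in A$, since $A\rho_\alpha A\subset A\rho_\alpha+J\m$.
The class of $c\rho_\alpha$ depends only on the image of $c$ in $A_{k-w_\alpha}$.
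Therefore
\begin{equation*}
a_k-ra_{k-1}+\sum_\alpha a_{k-w_\alpha}\ge1\qquad(k\ge0).
\end{equation*}
If $S=\sum_ka_k\tau^k$ were finite, then multiplying by $\tau^k$ and summing would give
$S\,(1-r\tau+\sum_\alpha\tau^{w_\alpha})\ge(1-\tau)^{-1}>0$.
This contradicts (\ref{GS inequality}).
\end{proof}

\section{Hilbert series}

\begin{dfn}
For a finitely generated group $H$, let $I_H$ be the augmentation ideal of $\Fp[H]$.
We put
\begin{equation*}
\gr H:=\bigoplus_{k\ge0}I_H^k/I_H^{k+1},\qquad
c_k(H):=\dim_{\Fp}I_H^k/I_H^{k+1},\qquad
h_H(t):=\sum_{k\ge0}c_k(H)t^k.
\end{equation*}
\end{dfn}

For $g\in H$, let $\overline{g}$ be the class of $g-1$ in $I_H/I_H^2$.
The map $g\mapsto\overline{g}$ is a homomorphism, and the classes of any generating set of $H$ generate the algebra $\gr H$.
In particular, the ring $\Fp[H]/I_H^k$ is finite for every $k$.
If $H$ has $r$ generators, then $h_H(t)\preceq(1-rt)^{-1}$, where $\preceq$ means inequality of all coefficients.

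The following bound is the elementary half of the product formulas of Falk--Randell \cite{FR} and Kohno \cite{Koh}.

\begin{lem}\label{semidirect}
Let $H=K\rtimes Q$, where $K$ and $Q$ are finitely generated and $Q$ acts trivially on $H_1(K,\mathbb{Z})$.
Then $h_H(t)\preceq h_K(t)h_Q(t)$.
\end{lem}

\begin{proof}
Let $R_K$ and $R_Q$ be the images of $\gr K$ and $\gr Q$ in $\gr H$.
For $q\in Q$ and $x\in K$, the element $c=qxq^{-1}x^{-1}$ lies in $[K,K]$, so $c-1\in I_K^2$.
The identity
\begin{equation*}
(q-1)(x-1)-(x-1)(q-1)=(c-1)xq
\end{equation*}
shows that $\overline{q}\,\overline{x}-\overline{x}\,\overline{q}\in R_K$.
Taking the commutator with $\overline{q}$ is a derivation, so it preserves $R_K$.
Consequently, the span of $R_KR_Q$ is stable under left multiplication by all $\overline{x}$ and all $\overline{q}$.
It contains $1$, and hence it is the whole of $\gr H$.
\end{proof}

For $n\ge3$, the moduli space of $n$ distinct ordered points on $\mathbb{P}^1$ is the affine variety
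\begin{equation*}
M_{0,n}=\{(z_1,\ldots,z_{n-3})\in\mathbb{A}^{n-3}\mid z_i\neq0,1,\ z_i\neq z_j\ (i\neq j)\}.
\end{equation*}
We put $G_n:=\pi_1(M_{0,n})$.

\begin{prop}\label{moduli group}
For $n\ge3$, we have $G_{n+1}\cong F\rtimes G_n$, where $F$ is free of rank $n-1$ and $G_n$ acts trivially on $H_1(F,\mathbb{Z})$.
Moreover,
\begin{equation}\label{Hilbert bound}
h_{G_n}(t)\preceq\prod_{i=2}^{n-2}\frac{1}{1-it}.
\end{equation}
\end{prop}

\begin{proof}
Write $z$ for the last coordinate on $M_{0,n+1}$.
Forgetting $z$ defines a fiber bundle $M_{0,n+1}\to M_{0,n}$ (\cite{FN}), whose fiber is the complement of $n-1$ points in $\mathbb{C}$.
It has the continuous section $z=2+\sum|z_i|$.
The homotopy sequence gives the semidirect product, with $F$ the fundamental group of the fiber.

The functions $z$, $z-1$ and $z-z_i$ are units on $M_{0,n+1}$, and their winding numbers identify $H_1(F,\mathbb{Z})$ with $\mathbb{Z}^{n-1}$.
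Thus $H_1(F,\mathbb{Z})$ injects into $H_1(G_{n+1},\mathbb{Z})$, on which conjugation acts trivially.
Since $G_3$ is trivial, (\ref{Hilbert bound}) follows from Lemma \ref{semidirect} by induction.
\end{proof}

From now on, we fix $d\ge3$ and put
\begin{equation*}
M:=M_{0,d+3},\qquad \overline{M}:=\overline{M}_{0,d+3}.
\end{equation*}
Here $\overline{M}_{0,d+3}$ is the moduli space of stable pointed curves of genus zero.
By \cite{Knu} and \cite{Keel}, it is smooth and projective, and its boundary $D=\overline{M}\setminus M=D_1\cup\cdots\cup D_m$ has simple normal crossings.
For each $j$, the open part $D_j^\circ:=D_j\setminus\bigcup_{i\neq j}D_i$ has the form
\begin{equation}\label{stratum}
D_j^\circ\cong M_{0,a+1}\times M_{0,b+1},\qquad a+b=d+3,\quad a,b\ge2.
\end{equation}

\begin{dfn}
Let $N_j$ be an open tubular neighborhood of $D_j^\circ$ in $\overline{M}\setminus\bigcup_{i\neq j}D_i$, and put $N_j^*:=N_j\setminus D_j^\circ$.
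We call $P_j:=\pi_1(N_j^*)$ the \textit{boundary group} of $D_j$.
A choice of path to the base point gives a homomorphism $P_j\to\pi_1(M)$.
\end{dfn}

\begin{prop}\label{convergence}
The series $h_{G_{d+2}}(\tau)$ and $h_{P_1}(\tau),\ldots,h_{P_m}(\tau)$ converge for $0<\tau<1/d$.
\end{prop}

\begin{proof}
By (\ref{Hilbert bound}), the series $h_{G_n}(\tau)$ converges for all $n\le d+2$.
By (\ref{stratum}), the variety $D_j^\circ$ is open in an affine space, so its normal line bundle is trivial.
Hence
\begin{equation*}
P_j\cong\mathbb{Z}\times G_{a+1}\times G_{b+1},\qquad a+1,\ b+1\le d+2.
\end{equation*}
Lemma \ref{semidirect} gives $h_{P_j}(t)\preceq(1-t)^{-1}h_{G_{a+1}}(t)h_{G_{b+1}}(t)$.
\end{proof}

\section{An infinite quotient of the fundamental group}

We first prove a statement about general semidirect products.

\begin{prop}\label{quotient}
Let $G=F\rtimes B$, where $F$ is free of rank $r\ge2$, and $B$ is finitely generated and acts trivially on $H_1(F,\mathbb{Z})$.
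Let $P_1,\ldots,P_m$ be finitely generated groups with homomorphisms to $G$.
Suppose that $h_B(\tau)$ and all $h_{P_j}(\tau)$ converge for some $\tau$ with $1/r<\tau<1$.
Then $G$ has a residually $p$ quotient $\Gamma$ of exponential growth in which every $P_j$ has finite image.
\end{prop}

\begin{proof}
In Step 1, we define an action of $G$ on the ring $A$ of Section 2.
In Step 2, we choose a $G$-stable ideal to which Lemma \ref{GS} applies.
In Step 3, we show that the action on the quotient ring has the required properties.

\textbf{Step 1}.
Let $x_1,\ldots,x_r$ be free generators of $F$.
The Magnus map $x_i\mapsto1+u_i$ identifies $A$ with the $I_F$-adic completion of $\Fp[F]$.
Conjugation by $b\in B$ on $F$ therefore extends to a continuous ring automorphism $a\mapsto b(a)$ of $A$.
We set
\begin{equation}\label{action}
(fb)\cdot a:=f\,b(a)\qquad(f\in F,\ b\in B,\ a\in A).
\end{equation}
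Since $(fb)(f'b')=f\,b(f')\,bb'$, this is a linear action of $G$ on $A$.

By assumption, $b(u_i)\equiv u_i$ modulo $\m^2$, so $B$ acts trivially on every $\m^k/\m^{k+1}$.
The same is true for $F$, because $F\subset1+\m$.
It follows that
\begin{equation}\label{filtration}
I_G^{\,l}\cdot\m^k\subset\m^{k+l}\qquad(k,l\ge0).
\end{equation}
We let $P_j$ act through its homomorphism to $G$.
Then (\ref{filtration}) also holds with $I_B$ or $I_{P_j}$ in place of $I_G$.

\textbf{Step 2}.
The series $h_B(\tau)$ and $h_{P_j}(\tau)$ converge, and $r\tau>1$.
Hence there is an integer $N\ge1$ such that
\begin{equation}\label{choice of N}
(r+1)\,h_B(\tau)\sum_{j=1}^m\sum_{k\ge N}c_k(P_j)\tau^k\le r\tau-1.
\end{equation}
Let $W\subset A$ be the span of $1,x_1,\ldots,x_r$, and put
\begin{equation*}
R:=\sum_{j=1}^m\Fp[B]\cdot I_{P_j}^N\cdot W\subset\m^N,
\end{equation*}
where the dots denote the action (\ref{action}).
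Let $J$ be the closure of the two-sided ideal generated by $R$.
The subspace $R$ is stable under $B$, which acts by continuous ring automorphisms, so $J$ is stable under $B$.
As a left ideal, $J$ is also stable under $F$.
Thus $J$ is stable under $G$.

We now count generators of $J$.
For each $l\ge0$, choose a set $\mathcal{B}_l\subset I_B^l$ of representatives for a basis of $I_B^l/I_B^{l+1}$.
Choose $\mathcal{P}_{j,k}\subset I_{P_j}^k$ in the same way.
Consider the family
\begin{equation}\label{relations}
\beta\cdot\pi\cdot v,\qquad
\beta\in\mathcal{B}_l,\quad\pi\in\mathcal{P}_{j,k},\quad v\in\{1,x_1,\ldots,x_r\},
\end{equation}
where $l\ge0$, $k\ge N$ and $1\le j\le m$.
By (\ref{filtration}), the element $\beta\cdot\pi\cdot v$ lies in $\m^{k+l}$, and we give it the weight $k+l$.

Let $s\ge N$.
Every element of $\Fp[B]$ is congruent modulo $I_B^s$ to a linear combination of the $\beta$.
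Every element of $I_{P_j}^N$ is congruent modulo $I_{P_j}^s$ to a linear combination of the $\pi$.
By (\ref{filtration}), the space $R$ is contained in the sum of $\m^s$ and the span of (\ref{relations}).
This holds for all $s\ge N$, so $J$ is the closure of the two-sided ideal generated by (\ref{relations}).

The sum of $\tau^{k+l}$ over the family (\ref{relations}) is the left-hand side of (\ref{choice of N}).
Therefore Lemma \ref{GS} applies.
In its notation, we obtain
\begin{equation}\label{growth}
\limsup_{k\to\infty}a_k^{1/k}\ge\tau^{-1}>1.
\end{equation}

\textbf{Step 3}.
The group $G$ acts on each of the finite-dimensional spaces $A_k=A/(J+\m^{k+1})$.
Let $\Gamma$ be the image of $G$ in $\prod_kGL(A_k)$.
By (\ref{filtration}), the action on $A_k$ is unipotent, so the image of $G$ in $GL(A_k)$ is a finite $p$-group.
Hence $\Gamma$ is residually $p$.

The space $A_k$ is spanned by the monomials of degree at most $k$ in the $u_i$.
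It is therefore spanned by the vectors $f\cdot1$, where $f$ is a word of length at most $k$ in the $x_i$.
Such a vector depends only on the image of $f$ in $\Gamma$, so these words represent at least $a_k$ distinct elements of $\Gamma$.
By (\ref{growth}), the group $\Gamma$ has exponential growth.

Finally, let $P_j'$ be the kernel of $P_j\to(\Fp[P_j]/I_{P_j}^N)^\times$.
It has finite index in $P_j$.
Take $g\in P_j'$, and write its image in $G$ as $fb$.
Since $g-1\in I_{P_j}^N$, we have $g\cdot v\equiv v$ modulo $J$ for all $v\in W$.
Taking $v=1$ gives $f\equiv1$ modulo $J$.
Taking $v=x_i$ then gives $b(x_i)\equiv x_i$ modulo $J$.
The $x_i$ generate the ring $A_k$, so $b$ induces the identity on $A_k$.
Thus $g$ acts trivially on every $A_k$, and the image of $P_j$ in $\Gamma$ is finite.
\end{proof}

\begin{thm}\label{moduli quotient}
There is a surjection $\varphi\colon\pi_1(M)\to\Gamma$ onto a residually $p$ group of exponential growth under which all the boundary groups $P_j$ have finite image.
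\end{thm}

\begin{proof}
By Proposition \ref{moduli group}, we have $\pi_1(M)=F\rtimes G_{d+2}$, where $F$ is free of rank $d+1$ and the action on $H_1(F,\mathbb{Z})$ is trivial.
Choose $\tau$ with $1/(d+1)<\tau<1/d$.
By Proposition \ref{convergence}, the hypotheses of Proposition \ref{quotient} are satisfied.
\end{proof}

\begin{rem}
The construction is effective.
For $d=3$ there are $25$ boundary divisors, and $h_{P_j}(t)\preceq\prod_{i=1}^3(1-it)^{-1}$ gives $c_k(P_j)\le\frac92\,3^k$.
With $\tau=2/7$, condition (\ref{choice of N}) follows from
\begin{equation*}
5\cdot\frac{49}{3}\cdot25\cdot\frac{63}{2}\left(\frac67\right)^N\le\frac17,
\end{equation*}
which holds for $N=85$.
\end{rem}

\begin{rem}
The group $\pi_1(M)$ is the pure mapping class group of the sphere with $d+3$ punctures, and the boundary groups are the stabilizers of essential simple closed curves.
Infinite hyperbolic quotients of mapping class groups, obtained by making such stabilizers finite, are constructed in \cite{BHMS} under residual finiteness assumptions on hyperbolic groups.
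Theorem \ref{moduli quotient} needs no such assumption, but we make no claim that $\Gamma$ is hyperbolic.
\end{rem}

\section{A compactification of the covering}\label{section compactification}

Let $\varphi\colon\pi_1(M)\to\Gamma$ be as in Theorem \ref{moduli quotient}, and let $\widetilde{M}\to M$ be the corresponding connected Galois covering.
The images of the $P_j$ are finitely many finite subgroups of a residually $p$ group.
Hence there is a normal subgroup $\Gamma'\subset\Gamma$ of finite $p$-power index which meets each of them trivially.
Being normal, $\Gamma'$ also meets all their conjugates trivially.

\begin{dfn}\label{definition U}
We put $U:=\widetilde{M}/\Gamma'$.
By the Riemann existence theorem, $U\to M$ is a connected finite \'etale Galois cover with group $\Gamma/\Gamma'$.
In particular, $U$ is a smooth affine variety of dimension $d$.
We denote by $\nu\colon Y\to\overline{M}$ the normalization of $\overline{M}$ in the function field of $U$.
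\end{dfn}

The variety $Y$ is normal and projective, and $\nu^{-1}(M)=U$.
The monodromy group of $\widetilde{M}\to U$ over a component of $\nu^{-1}(N_j^*)$ is the intersection of $\Gamma'$ with a conjugate of the image of $P_j$.
Therefore
\begin{equation}\label{trivial}
\widetilde{M}\to U\ \text{ is trivial over }\ \nu^{-1}(N_j^*)\ \text{ for every } j.
\end{equation}

\begin{prop}\label{extension}
The covering $\widetilde{M}\to U$ extends to a connected unramified Galois covering $\widetilde{Y}\to Y$ with group $\Gamma'$, which is trivial over $\nu^{-1}(D_j)$ for every $j$.
\end{prop}

\begin{proof}
We begin with the local form of $\nu$.
Let $\Omega$ be a coordinate polydisc of radius one centered at a point of $D$, such that $D\cap\Omega=\{z_1\cdots z_s=0\}$.
The fundamental group of $\Omega\setminus D$ is $\mathbb{Z}^s$.
Hence every finite connected covering of $\Omega\setminus D$ is a quotient of a covering of the form
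\begin{equation*}
(w_1,\ldots,w_d)\longmapsto(w_1^e,\ldots,w_s^e,w_{s+1},\ldots,w_d).
\end{equation*}
Since $Y$ is normal, each connected component $\Omega'$ of $\nu^{-1}(\Omega)$ is the quotient of the polydisc with coordinates $w_i$ by a subgroup of $(\mu_e)^s$.

Next, we extend the covering.
Let $D_j$ be the component of $D$ given by $z_1=0$.
The real torus
\begin{equation*}
T_\varepsilon:=\{|z_1|=\varepsilon,\ |z_2|=\cdots=|z_s|=1/2,\ z_{s+1}=\cdots=z_d=0\}
\end{equation*}
is a deformation retract of $\Omega\setminus D$ for $0<\varepsilon<1$.
The set $T_0$ is a compact subset of $D_j^\circ$, so $T_\varepsilon\subset N_j^*$ for small $\varepsilon>0$.
Now $\Omega'\cap U$ deformation retracts onto $\Omega'\cap\nu^{-1}(T_\varepsilon)$.
By (\ref{trivial}), the covering $\widetilde{M}\to U$ is trivial over $\Omega'\cap U$.

Let $\mathcal{T}$ be the sheaf of sections of $\widetilde{M}\to U$, and let $\iota\colon U\to Y$ be the inclusion.
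Since $Y$ is normal, every nonempty connected open subset of $Y$ meets $U$ in a nonempty connected set.
Therefore $\iota_*\mathcal{T}$ is constant on each $\Omega'$, and $\Gamma'$ acts simply transitively on its stalks.
So $\iota_*\mathcal{T}$ is the sheaf of sections of a Galois covering $\widetilde{Y}\to Y$ with group $\Gamma'$.
The space $\widetilde{Y}$ is connected because $\widetilde{M}$ is dense in it.

Lastly, we fix $j$ and construct a section over $\nu^{-1}(D_j)$.
By (\ref{trivial}), the sheaf $\iota_*\mathcal{T}$ has a section over $\nu^{-1}(N_j)$.
Let $\sigma$ be its restriction to $\nu^{-1}(D_j^\circ)$.
Take $\Omega$ as above, centered at a point of $D_j$ and with $D_j\cap\Omega=\{z_1=0\}$.
The set $\Omega'\cap\nu^{-1}(D_j^\circ)$ is the image of $\{w_1=0,\ w_2\cdots w_s\neq0\}$.
It is therefore connected, and dense in $\Omega'\cap\nu^{-1}(D_j)$.
As $\widetilde{Y}$ is trivial over $\Omega'$, the section $\sigma$ maps this set into a single sheet, and so it extends uniquely over $\Omega'\cap\nu^{-1}(D_j)$.
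By density, these local extensions agree on their overlaps.
We obtain a section over $\nu^{-1}(D_j)$, and its translates by $\Gamma'$ trivialize the covering there.
\end{proof}

\section{The boundary complex}

Theorem \ref{main intro} is the case $V=U$ of the following statement.

\begin{thm}\label{main}
Let $U$ be the variety of Definition \ref{definition U}, and let $f\colon V\to U$ be a finite surjective morphism from a smooth connected variety.
Then $V$ is affine, and the following hold.
\begin{enumerate}
\item The group $\pi_1(\Delta(V))$ surjects onto a residually $p$ group of exponential growth.
\item There are a good compactification $X$ of $V$ and a tower $\cdots\to X_2\to X_1\to X$ of connected finite \'etale Galois covers of unbounded $p$-power degree, each of which is trivial over every irreducible component of $X\setminus V$.
\end{enumerate}
\end{thm}

\begin{proof}
The variety $V$ is finite over $U$, hence affine.
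By Lemma \ref{good}, there is a good compactification $X$ of $V$ such that $f$ extends to $\overline{f}\colon X\to Y$.
Since $f$ is proper and $V$ is dense in $X$, we have $\overline{f}^{-1}(U)=V$.
Thus $\overline{f}$ maps each irreducible component $E_i$ of $X\setminus V$ into one of the closed subvarieties $\nu^{-1}(D_j)$.
By Proposition \ref{extension}, the pull-back of $\widetilde{Y}$ to $X$ is trivial over every $E_i$.

Let $\widetilde{X}$ be a connected component of this pull-back.
It is trivial over every $E_i$, and it is Galois over $X$ with group $\Gamma_V$, the image of $\pi_1(X)\to\Gamma'$.
We claim that $\Gamma_V$ has finite index in $\Gamma$.
Over a dense Zariski open subset $U_0\subset U$, the map $f$ is a finite covering, and $\pi_1(U_0)\to\pi_1(U)$ is surjective.
Hence the image of $\pi_1(V)$ has finite index in $\pi_1(U)$.
The claim follows, because $\pi_1(U)$ surjects onto $\Gamma'$.

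As a subgroup of finite index in $\Gamma$, the group $\Gamma_V$ is residually $p$ and has exponential growth.
By Lemma \ref{covering}, it is a quotient of $\pi_1(\Delta(V))$.
This proves (1).

Since $\Gamma_V$ is infinite and residually $p$, it has a strictly decreasing sequence of normal subgroups $K_1\supset K_2\supset\cdots$ of finite $p$-power index.
The coverings $X_k:=\widetilde{X}/K_k$ of $X$ are algebraic by the Riemann existence theorem, and they are trivial over every $E_i$.
This proves (2).
\end{proof}

\begin{cor}\label{every variety}
Every smooth connected variety of dimension $d\ge3$ contains a dense affine open subset which has a connected finite \'etale Galois cover $V$ of $p$-power degree satisfying {\rm(1)} and {\rm(2)} of Theorem \ref{main}.
\end{cor}

\begin{proof}
Let $V_0$ be a dense affine open subset of the given variety.
By Noether normalization, there is a finite surjective morphism $V_0\to\mathbb{A}^d$.
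Let $V_1$ be the preimage of $M\subset\mathbb{A}^d$, and let $V$ be a connected component of $V_1\times_MU$.
Then $V_1$ is affine, and $V\to V_1$ is a finite \'etale Galois cover whose group is a subgroup of the $p$-group $\Gamma/\Gamma'$.
The morphism $V\to U$ is finite, and it is surjective because both varieties are irreducible of dimension $d$.
Hence Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHMS}
J. Behrstock, M. Hagen, A. Martin, A. Sisto,
{\it A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups},
J. Topol. {\bf 17} (2024), no. 3.

\bibitem{BK}
F. Bogomolov, L. Katzarkov,
{\it Complex projective surfaces and infinite groups},
Geom. Funct. Anal. {\bf 8} (1998), 243--272.

\bibitem{Che}
P. Chenal,
{\it A proper arithmetic surface with infinite \'etale fundamental group},
arXiv:2610.05972.

\bibitem{Dan}
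V. I. Danilov,
{\it Polyhedra of schemes and algebraic varieties},
Mat. Sb. (N.S.) {\bf 97} (1975), 146--158.

\bibitem{EJ}
M. Ershov, A. Jaikin-Zapirain,
{\it Groups of positive weighted deficiency and their applications},
J. Reine Angew. Math. {\bf 677} (2013), 71--134.

\bibitem{EM}
J. D. Evans, M. Mauri,
{\it Constructing local models for Lagrangian torus fibrations},
Ann. H. Lebesgue {\bf 4} (2021), 537--570.

\bibitem{FN}
E. Fadell, L. Neuwirth,
{\it Configuration spaces},
Math. Scand. {\bf 10} (1962), 111--118.

\bibitem{FR}
M. Falk, R. Randell,
{\it The lower central series of a fiber-type arrangement},
Invent. Math. {\bf 82} (1985), 77--88.

\bibitem{Gol}
E. S. Golod,
{\it On nil-algebras and finitely approximable $p$-groups},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 28} (1964), 273--276.

\bibitem{GS}
E. S. Golod, I. R. Shafarevich,
{\it On the class field tower},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 28} (1964), 261--272.

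\bibitem{Hac}
P. Hacking,
{\it The homology of tropical varieties},
Collect. Math. {\bf 59} (2008), 263--273.

\bibitem{HMR}
F. Hajir, C. Maire, R. Ramakrishna,
{\it Cutting towers of number fields},
Ann. Math. Qu\'ebec {\bf 45} (2021), 321--345.

\bibitem{Hir}
H. Hironaka,
{\it Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II},
Ann. of Math. {\bf 79} (1964), 109--326.

\bibitem{Keel}
S. Keel,
{\it Intersection theory of moduli space of stable $n$-pointed curves of genus zero},
Trans. Amer. Math. Soc. {\bf 330} (1992), 545--574.

\bibitem{Knu}
F. F. Knudsen,
{\it The projectivity of the moduli space of stable curves. II, III},
Math. Scand. {\bf 52} (1983), 161--212.

\bibitem{Koh}
T. Kohno,
{\it S\'erie de Poincar\'e--Koszul associ\'ee aux groupes de tresses pures},
Invent. Math. {\bf 82} (1985), 57--75.

\bibitem{KX}
J. Koll\'ar, C. Xu,
{\it The dual complex of Calabi--Yau pairs},
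Invent. Math. {\bf 205} (2016), 527--557.

\bibitem{LR}
B. Lasell, M. Ramachandran,
{\it Observations on harmonic maps and singular varieties},
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 29} (1996), 135--148.

\bibitem{Mil}
J. Milnor,
{\it Morse theory},
Annals of Mathematics Studies 51, Princeton University Press, 1963.

\bibitem{Nori}
M. V. Nori,
{\it Zariski's conjecture and related problems},
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 16} (1983), 305--344.

\bibitem{OAI}
OpenAI,
{\it A surface counterexample to Shafarevich holomorphic convexity},
preprint, 2026, github.com/openai/math.

\bibitem{Pay}
S. Payne,
{\it Boundary complexes and weight filtrations},
Michigan Math. J. {\bf 62} (2013), 293--322.

\bibitem{Sim}
C. Simpson,
{\it The dual boundary complex of the $SL_2$ character variety of a punctured sphere},
Ann. Fac. Sci. Toulouse Math. (6) {\bf 25} (2016), 317--361.

\bibitem{Ste}
D. A. Stepanov,
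{\it A remark on the dual complex of a resolution of singularities},
Uspekhi Mat. Nauk {\bf 61} (2006), no. 1, 185--186.

\bibitem{Thu}
A. Thuillier,
{\it G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne. Application au type d'homotopie de certains sch\'emas formels},
Manuscripta Math. {\bf 123} (2007), 381--451.

\bibitem{Vin}
E. B. Vinberg,
{\it On the theorem concerning the infinite-dimensionality of an associative algebra},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 29} (1965), 209--214.

\bibitem{Zuo}
K. Zuo,
{\it Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds},
J. Reine Angew. Math. {\bf 472} (1996), 139--156.

\end{thebibliography}

\end{document}
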